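\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rea}{\mathbf{R}}
\newcommand{\hmeas}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\intd}[1]{\,\mathrm{d}#1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\E}{\mathbf{E}}

\begin{document}

\title[Dimension comparison in sub-Riemannian manifolds]{Gromov's dimension
comparison problem in sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The possible pairs of Riemannian and Carnot--Carath\'eodory Hausdorff
dimensions of a subset are determined for all equiregular, all real-analytic
and generic smooth sub-Riemannian manifolds, and every pair is attained by a
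compact set for which both Hausdorff measures are positive and finite. For
arbitrary smooth structures the sharp lower bound is still explicit, whereas
the sharp upper bound is shown to be very flexible.
\end{abstract}

\maketitle

\section{Introduction}

A subset of a sub-Riemannian manifold has two Hausdorff dimensions, one for
the Carnot--Carath\'eodory metric and one for an auxiliary Riemannian metric.
The question of how they are related goes back to Gromov
\cite[Section 0.6]{Gromov96}. Balogh, Tyson and Warhurst \cite{BTW08,BTW09}
formulated it as the \emph{dimension comparison problem}: given a
sub-Riemannian manifold, determine the set of all pairs of numbers that occur
as the two dimensions of one subset.

The problem was solved for the first Heisenberg group in \cite{BRSC03,BT05}
and for all Carnot groups in \cite{BTW09}. Rajala and Vilppolainen
\cite[Theorem 5.4]{RV11} completed the proof that the bounds in Carnot groups
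are sharp at the level of Hausdorff measures, and the geometry of the extremal
sets was studied in \cite{MV17,Venieri18}. For manifolds other than groups,
the general results we know of concern the dimension of smooth objects:
\begin{itemize}
\item[-] an equiregular manifold \cite{Mitchell85} and its smooth
submanifolds \cite[Section 0.6.B]{Gromov96},
\item[-] an equisingular submanifold of a singular sub-Riemannian manifold,
and hence a manifold stratified by such submanifolds
\cite[Section 1.3.A]{Gromov96}, \cite{GJ15}.
\end{itemize}

In this paper, we solve the dimension comparison problem for equiregular,
real-analytic and generic smooth structures (Theorem~\ref{mainthm}) and
describe what remains true for all smooth ones (Theorem~\ref{smooththm}). The
horizontal extremal sets in \cite{BTW09,RV11} are built from self-similar
sets, which requires translations and dilations. We use instead a random
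construction that depends only on the volume of the intersection of two balls,
one for each metric. Since it treats the metrics symmetrically, it also allows
both of them to be sub-Riemannian.

Let $M$ be a connected smooth manifold of dimension $n$. A \emph{structure} on
$M$ is a finite family $X=(X_1,\dots,X_m)$ of smooth vector fields. Let
$\cD^k$ be the $C^\infty(M)$-module generated by the iterated brackets $X_I$
of length $|I|\leq k$, and let $D^k(x)\subset T_xM$ be the set of its values
at $x$. We always assume that there is an $s$ such that $D^s(x)=T_xM$ for
every $x$. The distance $d(x,y)$ is the infimum of those $T$ for which $x$ is
joined to $y$ by an absolutely continuous curve $\gamma\colon[0,T]\to M$ with
\begin{equation}\label{horizontal}
\dot\gamma=\sum_j h_j\,X_j(\gamma),\qquad \sum_j h_j^2\leq1
\end{equation}
almost everywhere. It induces the topology of $M$. The structure is
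\emph{equiregular} if $\dim D^k(x)$ does not depend on $x$, and
\emph{analytic} if $M$ is real-analytic and $\cD^1$ is locally generated by
finitely many real-analytic vector fields. It is \emph{Riemannian} if one can
take $s=1$; then $d$ is locally bi-Lipschitz equivalent to any Riemannian
distance.

Let $X'$ be a second structure on $M$. Everything associated with it is marked
by a prime. In particular, $\dim S$ and $\dim' S$ are the Hausdorff dimensions
of $S\subset M$ with respect to $d$ and $d'$. Define
\[
\Delta=\{(\dim S,\dim' S);\ S\subset M\}
\]
and
\[
\varphi(\alpha)=\sup\{\dim' S;\ \dim S\leq\alpha\},\qquad
\varphi'(\beta)=\sup\{\dim S;\ \dim' S\leq\beta\}.
\]
The original problem is to find $\Delta$ when $X$ is Riemannian.

A non-empty embedded submanifold $N$ of $M$ is a \emph{stratum} if for all
$k$ and $l$ the numbers
\[
\dim D^k(x),\qquad \dim D'^{\,l}(x),\qquad
\dim\big(D^k(x)\cap D'^{\,l}(x)\cap T_xN\big)
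\]
do not depend on $x\in N$. If $X$ is Riemannian, the strata are the
equisingular submanifolds of \cite{Gromov96,GJ15}. Any two flags in a vector
space have a common adapted basis. Thus a stratum of dimension $p$ has a
\emph{type}, namely a list $w=((u_1,v_1),\dots,(u_p,v_p))$ of pairs of positive
integers, unique up to order, such that
\[
\dim\big(D^k(x)\cap D'^{\,l}(x)\cap T_xN\big)
=\#\{i;\ u_i\leq k,\ v_i\leq l\}.
\]
For any such list let $Q=\sum_iu_i$ and $Q'=\sum_iv_i$, and let
\[
\varphi_w(\alpha)=\max\Big\{\sum_i t_iv_i;\ t\in[0,1]^p,\
\sum_i t_iu_i\leq\alpha\Big\}.
\]
The function $\varphi'_w$ is defined by exchanging $u_i$ and $v_i$. To compute
$\varphi_w(\alpha)$ for $\alpha\in[0,Q]$, order the pairs so that $v_i/u_i$ is
non-increasing and write $\alpha=u_1+\dots+u_{j-1}+\tau u_j$ with
$\tau\in[0,1]$. With $\theta=v_j/u_j$,
\begin{equation}\label{dual}
\varphi_w(\alpha)=v_1+\dots+v_{j-1}+\tau v_j
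=\theta\alpha+\sum_i(v_i-\theta u_i)^+,
\end{equation}
because the last expression bounds every admissible sum and is attained at
$t=(1,\dots,1,\tau,0,\dots,0)$. Hence $\varphi_w$ is piecewise linear,
increases strictly from $0$ to $Q'$ on $[0,Q]$, and is constant afterwards.

\begin{theorem}\label{mainthm}
Suppose that $M$ is a countable union of strata, and let $\cT$ be the finite
set of their types. Then
\[
\varphi=\max_{w\in\cT}\varphi_w,\qquad \varphi'=\max_{w\in\cT}\varphi'_w,
\]
and
\begin{equation}\label{region}
\Delta=\{(\alpha,\beta)\in[0,\infty)^2;\
\beta\leq\varphi(\alpha),\ \alpha\leq\varphi'(\beta)\}.
\end{equation}
For every $(\alpha,\beta)\in\Delta$ there is a compact set $S\subset M$ such
that
\[
0<\hmeas_d^\alpha(S)<\infty\qquad\text{and}\qquad
0<\hmeas_{d'}^\beta(S)<\infty.
\]
The hypothesis holds in each of the following cases:
\begin{enumerate}[label=\roman*)]
\item $X$ is Riemannian and $X'$ is equiregular,
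\item $M$ is real-analytic and each of $X$, $X'$ is analytic or Riemannian,
\item $X$ is Riemannian and $X'$ is generic, or the pair $(X,X')$ is generic.
\end{enumerate}
\end{theorem}

Here \emph{generic} means belonging to a certain residual set, in the Whitney
$C^\infty$ topology, of families with a given number of vector fields.

In case i) the manifold itself is a stratum, and the formula of \cite{BTW09}
turns out to hold without change. Singular points produce other shapes. For
the Martinet fields $\partial_x$, $\partial_y+x^2\partial_z$, compared with
the Euclidean metric, the strata $\{x\neq0\}$ and $\{x=0\}$ have types
$((1,1),(1,1),(1,2))$ and $((1,1),(1,3))$. So $\Delta$ is the pentagon with
vertices $(0,0)$, $(2,2)$, $(3,4)$, $(2,4)$, $(1,3)$. For the fields
$\partial_x$, $\partial_y$, $x\partial_z$, $y\partial_z$ the set $\Delta$ is
not convex: it consists of the triangle with vertices $(0,0)$, $(1,2)$, $(2,2)$
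and the segment from $(2,2)$ to $(3,3)$. For the left- and right-invariant
structures of the first Heisenberg group, the centre has type $((2,2))$ and its
complement has type $((1,1),(1,2),(2,1))$. This gives the sharp bound
\[
\dim(S^{-1})\leq\min\big\{2\dim S,\ \dim S+1,\ \tfrac12\dim S+2\big\}
\]
for the dimension of the set of inverses.

Some hypothesis is needed in Theorem~\ref{mainthm}, as the next result shows.
For $x\in M$ define the weights $v_1(x)\leq\dots\leq v_n(x)$ by
$\dim D'^{\,k}(x)=\#\{i;\ v_i(x)\leq k\}$, and let
$w(x)=((1,v_1(x)),\dots,(1,v_n(x)))$. The point $x$ is \emph{regular} if $w$
is constant near $x$.

\begin{theorem}\label{smooththm}
\leavevmode
\begin{enumerate}[label=\roman*)]
\item For any two smooth structures \eqref{region} holds, the functions
$\varphi$ and $\varphi'$ are non-decreasing, and $\varphi(\alpha)/\alpha$ and
$\varphi'(\beta)/\beta$ are non-increasing.
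\item If $X$ is Riemannian and $X'$ is any smooth structure, then $\varphi'$
is the maximum of $\varphi'_{w(x)}$ over the regular points $x$.
\item Let $k$ be a positive integer and let $\psi\colon[0,k]\to[0,\infty)$ be
non-decreasing with $\psi(0)=0$. Suppose that $\psi(\alpha)/\alpha$ is
non-increasing, bounded and at least $1$ on $(0,k]$. Then there is a smooth
structure $X'$ on $\rea^{2k+1}$ such that, with $d$ the Euclidean metric,
$\varphi=\psi$ on $[0,k]$.
\end{enumerate}
\end{theorem}

When $X$ is Riemannian, $\alpha\leq\varphi(\alpha)\leq s\alpha$ on $[0,n]$.
Together with part i) this shows that all the conditions on $\psi$ in part
iii) are necessary. Thus the lower boundary of $\Delta$ is explicit for every
smooth structure, while the upper boundary need not be piecewise linear and
cannot in general be read from the weights.

Theorem~\ref{mainthm} rests on two geometric facts, which are proved in
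Section~\ref{geometrysection}. Let $Y$ be a locally compact second countable
space whose topology is induced by each of two metrics $d$ and $d'$, and let
$w$ be a list of $p\geq1$ pairs of positive numbers. We say that $Y$ has
\emph{volume type} $w$ if there is a Radon measure $\lambda$ on $Y$ such that,
for every compact $K\subset Y$,
\begin{equation}\label{volume}
\lambda\big(B(x,r)\cap B'(x,\rho)\big)\approx
V_w(r,\rho):=\prod_{i=1}^p\min(r^{u_i},\rho^{v_i})
\end{equation}
uniformly for $x\in K$ and all sufficiently small $r$ and $\rho$.

\begin{proposition}\label{volumeprop}
A stratum of positive dimension and type $w$, with the restrictions of $d$ and
$d'$, has volume type $w$.
\end{proposition}

\begin{proposition}\label{strataprop}
In cases ii) and iii) of Theorem~\ref{mainthm}, $M$ is a countable union of
strata.
\end{proposition}

For a single structure, a uniform ball-box theorem on equisingular
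submanifolds is proved in \cite{GJ15}, where it is also pointed out that
analytic and generic structures can be stratified. We need both facts for two
structures at once and give direct proofs. The main step is then the following
statement about metric spaces.

\begin{theorem}\label{auxthm}
Let $Y$ have volume type $w$, let $\alpha\in[0,Q]$ and let
$\beta=\varphi_w(\alpha)$.
\begin{enumerate}[label=\roman*)]
\item For every compact $K\subset Y$ there is a constant $C$ such that
$\hmeas_{d'}^\beta(S)\leq C\hmeas_d^\alpha(S)$ for all $S\subset K$.
\item There is a compact $S\subset Y$ for which $\hmeas_d^\alpha(S)$ and
$\hmeas_{d'}^\beta(S)$ are both positive and finite.
\end{enumerate}
\end{theorem}

The monotonicity in Theorem~\ref{smooththm} comes from a lemma that requires
no information about volumes.

\begin{lemma}\label{mainlemma}
Let $Y$ be a compact space whose topology is induced by each of two metrics
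$d$ and $d'$. If\/ $\dim Y<a$ and\/ $\dim' Y>b>0$, then for every $t\in(0,1)$
there is a compact $S\subset Y$ with\/ $\dim S\leq ta$ and\/ $\dim' S\geq tb$.
\end{lemma}

The proofs of Theorem~\ref{auxthm}~ii) and Lemma~\ref{mainlemma} adapt a
technique from the study of random limsup sets \cite{EJJ20,FJJS18,Persson15}.
A measure is replaced by a sum of small independent random pieces, the
interaction of different pieces is computed by independence, and the
interaction of a piece with itself is estimated separately. Iterating this
with almost no loss of mass or gain of energy is the scheme of
\cite[Lemma 1.4]{EJJ20}. In Theorem~\ref{auxthm} the exponent is critical, so
we control a Frostman constant in place of an energy and discard the small
part of the measure where it is too large.

\subsection*{Notation and conventions}
Open balls for $d$ and $d'$ are denoted by $B(x,r)$ and $B'(x,\rho)$, and
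$\overline B(x,r)=\{y;\ d(x,y)\leq r\}$. We write $f\lesssim g$ if $f\leq Cg$
for a constant $C$ independent of the points and radii involved, and
$f\approx g$ if $f\lesssim g\lesssim f$. We use the following theorem of
Howroyd \cite{Howroyd95} (see also \cite[Chapter 8]{Mattila95}). If $A$ is a
Borel subset of a compact metric space and $\hmeas^b(A)>0$, then $A$ contains a
compact set of positive and finite $\hmeas^b$-measure, and $A$ carries a
non-zero finite measure giving mass at most $\rho^b$ to every ball of radius
$\rho$.

\section{Proof of Lemma~\ref{mainlemma}}

Choose $a_0\in(\dim Y,a)$ and $b_0\in(b,\dim' Y)$, and a non-zero measure
$\mu$ on $Y$ with $\mu(B'(y,\rho))\leq\rho^{b_0}$ for all $y$ and $\rho$. Put
$\sigma=tb$ and
\[
I(\nu)=\iint d'(y,z)^{-\sigma}\intd{\nu(y)}\intd{\nu(z)}.
\]
Call a non-zero measure $\nu$ \emph{dominated} if $\nu\leq L\mu$ for some
$L$. For such $\nu$ and a Borel set $A$,
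\begin{equation}\label{selfenergy}
I(\nu|_A)\leq\nu(A)\int_0^\infty
\min\big(\nu(A),L\tau^{-b_0/\sigma}\big)\intd\tau
\lesssim\nu(A)^{2-\sigma/b_0},
\end{equation}
where the constant depends on $L$. In particular $0<I(\nu)<\infty$.

\begin{lemma}\label{thinlemma}
Let $\nu$ be dominated and let $\varepsilon\in(0,1)$. Then there is a
dominated measure $\nu^*$ with $\supp\nu^*\subset\supp\nu$ such that
\begin{enumerate}[label=\roman*)]
\item $|\nu^*(Y)-\nu(Y)|\leq\varepsilon\nu(Y)$,
\item $\supp\nu^*$ is covered by closed balls $\overline B(x_j,r_j)$ with
$r_j\leq\varepsilon$ and $\sum_jr_j^{ta}\leq1$,
\item $I(\nu^*)\leq(1+\varepsilon)^2I(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta\in(0,\varepsilon)$. Since $Y$ is compact and
$\hmeas_d^{a_0}(Y)=0$, there is a finite partition of $Y$ into Borel sets
$A_j\subset B(x_j,r_j)$ with $r_j\leq\delta$ and $\sum_jr_j^{a_0}\leq\delta$.
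Let $m_j=\nu(A_j)$ and $m_*=\max_jm_j$. The $d'$-diameters of the sets $A_j$
tend to $0$ uniformly as $\delta\to0$, and hence $m_*\to0$. We may assume that
$m_*\leq1$.

Let $J=\{j;\ m_j\geq r_j^{a_0}\}$, so that $\sum_{j\notin J}m_j\leq\delta$.
Let $\zeta_j$, $j\in J$, be independent random variables such that
$\zeta_j=1/p_j$ with probability $p_j=m_j^{1-t}$ and $\zeta_j=0$ otherwise.
Define
\[
\nu^*=\sum_{j\in J}\zeta_j\,\nu|_{A_j}.
\]
The mean of $\nu^*(Y)$ is within $\delta$ of $\nu(Y)$, and its variance is at
most $\sum_{j\in J}m_j^2/p_j\leq m_*^t\nu(Y)$. Moreover,
\[
\E\sum_{\zeta_j\neq0}r_j^{ta}=\sum_{j\in J}m_j^{1-t}r_j^{ta}
\leq\delta^{t(a-a_0)}\nu(Y).
\]
Thus i) and ii) hold with probability tending to $1$ as $\delta\to0$.

By independence and \eqref{selfenergy},
\[
\E I(\nu^*)\leq I(\nu)+\sum_{j\in J}p_j^{-1}I(\nu|_{A_j})
\leq I(\nu)+Cm_*^{\,t-\sigma/b_0}\nu(Y).
\]
Since $t>\sigma/b_0$, this is at most $(1+\varepsilon)I(\nu)$ for small
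$\delta$. By Markov's inequality, iii) then has probability at least
$\varepsilon/(1+\varepsilon)$. So for small $\delta$ some outcome satisfies
all three conditions.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mainlemma}]
Let $\nu_0=\mu$, and obtain $\nu_k$ from $\nu_{k-1}$ by Lemma~\ref{thinlemma}
with $\varepsilon=2^{-k}$. The masses $\nu_k(Y)$ are bounded and bounded away
from $0$, and the energies $I(\nu_k)$ are bounded. Let $\nu$ be a weak-$*$
limit of a subsequence and let $S=\supp\nu$. Then $\nu\neq0$, and
$I(\nu)<\infty$ by lower semicontinuity, so that $\dim' S\geq\sigma=tb$. Since
$S\subset\supp\nu_k$ for every $k$, property ii) gives
$\hmeas_d^{ta}(S)<\infty$.
\end{proof}

\section{Proof of Theorem~\ref{auxthm}}

Let $K\subset Y$ be compact. The two metrics induce the same topology, so for
every $\rho>0$ there is an $r>0$ such that $B(x,r)\subset B'(x,\rho)$ for all
$x\in K$, and the same holds with the metrics exchanged. Keeping one radius
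fixed in \eqref{volume} therefore gives
\begin{equation}\label{regular}
\lambda(B(x,r))\approx r^Q,\qquad\lambda(B'(x,\rho))\approx\rho^{Q'}
\end{equation}
for $x\in K$ and small $r$ and $\rho$.

\begin{proof}[Proof of Theorem~\ref{auxthm} i)]
If $\alpha=0$, both measures are the counting measure. Let $\alpha>0$ and let
$\theta$ be as in \eqref{dual}. Suppose that $A\subset K$ has $d$-diameter
less than a small number $r$, and put $\rho=r^{1/\theta}$. If
$y_1,\dots,y_q\in A$ are $\rho$-separated for $d'$, then the sets
$B(y_j,r)\cap B'(y_j,\rho/2)$ are disjoint subsets of $B(y_1,2r)$. By
\eqref{volume}, \eqref{regular} and \eqref{dual},
\begin{equation}\label{count}
q\lesssim\prod_i\max\big(1,r^{u_i}\rho^{-v_i}\big)
=\rho^{\theta\alpha-\beta}=r^\alpha\rho^{-\beta}.
\end{equation}
Thus $A$ is covered by $q$ balls $B'(y_j,\rho)$ with
$q\rho^\beta\lesssim r^\alpha$. Applying this to each member of a fine cover
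of $S$ proves the claim.
\end{proof}

In view of i), for part ii) it is enough to find a compact set $S$ with
\begin{equation}\label{goal}
\hmeas_d^\alpha(S)<\infty\qquad\text{and}\qquad\hmeas_{d'}^\beta(S)>0.
\end{equation}
If $\alpha=0$ a point will do, and if $\alpha=Q$ any compact set with
non-empty interior will do, by \eqref{regular}. From now on $0<\alpha<Q$, and
hence $0<\beta<Q'$.

There is a $t\in[0,1]^p$ such that $\alpha=\sum_it_iu_i$ and
$\beta=\sum_it_iv_i$. Consequently
\begin{equation}\label{interpolate}
V_w(r,\rho)\leq\prod_ir^{(1-t_i)u_i}\rho^{t_iv_i}=r^{Q-\alpha}\rho^\beta.
\end{equation}
Fix $x_0\in Y$, a compact neighbourhood $K$ of $x_0$, and $R\in(0,1)$ so small
that $\overline B(x_0,4R)\subset K$ and that \eqref{volume} and
\eqref{regular} hold on $K$ for radii at most $2R$. Let $\lambda_{x,r}$ be the
normalised restriction of $\lambda$ to $B(x,r)$. There is a constant $C_0$
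such that
\begin{equation}\label{twobounds}
\lambda(K\cap B'(y,\rho))\leq C_0\rho^{Q'},\qquad
\lambda_{x,r}(B'(y,\rho))\leq C_0r^{-\alpha}\rho^\beta
\end{equation}
for all $x\in\overline B(x_0,3R)$, $r\leq R$, $y\in Y$ and $\rho>0$. For
$\rho>R$ this is clear. For $\rho\leq R$, move the centres to a point of the
intersection in question, double the radii, and use \eqref{volume},
\eqref{regular} and \eqref{interpolate}.

For a measure $\mu$ on $Y$ let
\[
\|\mu\|=\sup\{\rho^{-\beta}\mu(B'(y,\rho));\ y\in Y,\ \rho>0\}.
\]
By \eqref{twobounds}, this is finite for any probability measure on $K$ that
has bounded density with respect to $\lambda$. Put $A=4^\beta(C_0+1)$.

\begin{lemma}\label{steplemma}
Let $\mu$ be a probability measure on $\overline B(x_0,3R)$ with bounded
density, and let $\varepsilon>0$. For every sufficiently small $r$ there is a
probability measure $\mu^*$ with bounded density such that
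\begin{enumerate}[label=\roman*)]
\item $\supp\mu^*$ is covered by $\lceil r^{-\alpha}\rceil$ balls
$\overline B(x_j,r)$ with $x_j\in\supp\mu$,
\item $\|\mu^*\|\leq(1+\varepsilon)\max(A,\|\mu\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ with
$(1-\eta)^{-1}(1+\eta)(1+2\eta)^\beta\leq1+\varepsilon$. Let $r\leq R$ and
$q=\lceil r^{-\alpha}\rceil$, let $x_1,\dots,x_q$ be independent random points
with distribution $\mu$, and define
\[
\nu_j=\lambda_{x_j,r},\qquad\nu=\frac1q\sum_{j=1}^q\nu_j.
\]
By \eqref{twobounds}, for all $y$ and $\rho$,
\begin{equation}\label{own}
q^{-1}\nu_j(B'(y,\rho))\leq C_0\rho^\beta.
\end{equation}
The mean measure $\E\nu_j$ is carried by $K$ and has density
\[
y\mapsto\int_{B(y,r)}\lambda(B(x,r))^{-1}\intd{\mu(x)}.
\]
By \eqref{regular}, this is bounded by a number $L$ that depends on $\mu$ but
not on $r$. Hence
\begin{equation}\label{others}
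\E\nu_j(B'(y,\rho))\leq C_0L\rho^{Q'}.
\end{equation}

Small balls are considered first. Since $\beta<Q'$, there is a $k_0$,
independent of $r$, such that
$C_0L\sum_{k\geq k_0}2^{-k(Q'-\beta)}\leq\eta/2$. Let
\[
G=\big\{y\in Y;\ \nu(B'(y,2^{-k}))\leq(C_0+1)2^{-k\beta}
\text{ for all }k\geq k_0\big\}.
\]
If $y\notin G$, then \eqref{own} shows that for every $j$,
\[
\sum_{k\geq k_0}2^{k\beta}\,\frac1q\sum_{i\neq j}\nu_i(B'(y,2^{-k}))>1.
\]
Integrate this with respect to $\nu_j$ and take expectations. The measures
$\nu_i$, $i\neq j$, are independent of $\nu_j$, so \eqref{others} gives
$\E\nu_j(Y\setminus G)\leq\eta/2$. Therefore, with probability at least $1/2$,
\begin{equation}\label{goodmass}
\nu(G)\geq1-\eta.
\end{equation}
Let $\rho_0=2^{-k_0-1}$. If $\rho\leq\rho_0$ and $B'(y,\rho)$ contains a point
$z\in G$, then $B'(y,\rho)\subset B'(z,2^{-k})$ for some $k\geq k_0$ with
$2^{-k}<4\rho$. Thus
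\begin{equation}\label{smallballs}
\nu(G\cap B'(y,\rho))\leq A\rho^\beta\qquad\text{for }y\in Y,\ \rho\leq\rho_0.
\end{equation}

To treat large balls, partition $\supp\mu$ into finitely many Borel sets $P$
of $d'$-diameter at most $\eta\rho_0$. Since $q\to\infty$ as $r\to0$, the law
of large numbers shows that, with probability tending to $1$,
\begin{equation}\label{lln}
q^{-1}\#\{j;\ x_j\in P\}\leq(1+\eta)\mu(P)\qquad\text{for every }P.
\end{equation}
Take $r$ so small that $B(x,r)\subset B'(x,\eta\rho_0)$ for all $x\in K$, and
that \eqref{goodmass} and \eqref{lln} hold together for some outcome. Fix such
an outcome. If $\rho>\rho_0$ and $\nu_j(B'(y,\rho))>0$, then the set $P$
containing $x_j$ lies in $B'(y,(1+2\eta)\rho)$. Hence
\begin{equation}\label{largeballs}
\nu(B'(y,\rho))\leq(1+\eta)(1+2\eta)^\beta\|\mu\|\rho^\beta
\qquad\text{for }y\in Y,\ \rho>\rho_0.
\end{equation}
The measure $\mu^*=\nu(G)^{-1}\nu|_G$ satisfies i) by construction, and ii) by
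\eqref{goodmass}, \eqref{smallballs} and \eqref{largeballs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{auxthm} ii)]
Let $\mu_0=\lambda_{x_0,R}$ and $r_0=R$. Obtain $\mu_k$ from $\mu_{k-1}$ by
Lemma~\ref{steplemma} with $\varepsilon=2^{-k}$ and a radius
$r_k\leq r_{k-1}/2$. Every point of $\supp\mu_k$ is within $d$-distance $r_k$
of $\supp\mu_{k-1}$. So all the supports stay in $\overline B(x_0,3R)$, and
the lemma applies at each step. Moreover,
\[
\sup_k\|\mu_k\|\leq\max(A,\|\mu_0\|)\prod_{k\geq1}(1+2^{-k})<\infty.
\]
Let $\mu$ be a weak-$*$ limit of a subsequence and let $S=\supp\mu$. Then
$\mu$ is a probability measure, and $\|\mu\|<\infty$ since the balls in the
definition are open. The mass distribution principle gives
$\hmeas_{d'}^\beta(S)>0$. As $\sum_{l>k}r_l\leq r_k$, the set $S$ is covered
by $\lceil r_k^{-\alpha}\rceil$ closed $d$-balls of radius $2r_k$, for every
$k\geq1$. Thus $\hmeas_d^\alpha(S)\leq4^\alpha$, which proves \eqref{goal}.
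\end{proof}

\section{Balls and strata in sub-Riemannian manifolds}\label{geometrysection}

\subsection{Intersections of balls in a stratum}

Upper bounds for the distance come from the theorem of Nagel, Stein and
Wainger \cite[Theorem 4]{NSW85}. It implies that if $x$ lies in a fixed
compact set, $\delta$ is small, and $x$ is joined to $y$ by a curve
$\gamma\colon[0,1]\to M$ with
\begin{equation}\label{nsw}
\dot\gamma=\sum_{|I|\leq s}a_I\,X_I(\gamma),\qquad|a_I|\leq\delta^{|I|},
\end{equation}
then $d(x,y)\lesssim\delta$. Lower bounds come from the known fact that
exponential coordinates are privileged (see \cite{Jean14}). We include a
proof, since uniformity at singular points is needed.

\begin{lemma}\label{privileged}
Let $E_i\in\cD^{u_i}$ for $i=1,\dots,n$, and let $K\subset M$ be compact.
Suppose that for all $x\in K$ and all $k$, the vectors $E_i(x)$ with
$u_i\leq k$ form a basis of $D^k(x)$. Let $z^x$ be the local inverse at $0$ of
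$\xi\mapsto\exp(\sum_i\xi_iE_i)(x)$. Then
\[
|z_i^x(y)|\lesssim d(x,y)^{u_i}
\]
whenever $x\in K$, $y\in M$ and $d(x,y)$ is small.
\end{lemma}

\begin{proof}
Fix $x\in K$ and $i$. We show by induction on $l$ that
\begin{equation}\label{order}
(W_1\cdots W_l\,z_i^x)(x)=0\qquad\text{if }W_a\in\cD^{k_a}
\text{ and }k_1+\dots+k_l<u_i.
\end{equation}
This is clear for $l=0$. Let $l\geq1$. Since
$[\cD^k,\cD^{k'}]\subset\cD^{k+k'}$, the induction hypothesis shows that the
left-hand side does not change when the factors are permuted. It vanishes if
$W_1(x)=0$, and hence if any factor vanishes at $x$. So each $W_a$ may be
replaced by a linear combination, with constant coefficients, of the fields
$E_j$ with $u_j\leq k_a$. It is therefore enough to consider $W_a=E_{j_a}$
with $\sum_au_{j_a}<u_i$. By symmetry, the left-hand side is then a multiple
of the coefficient of $\xi_{j_1}\cdots\xi_{j_l}$ in
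\[
\Big(\big(\textstyle\sum_j\xi_jE_j\big)^lz_i^x\Big)(x)
=\dfrac{\mathrm d^l}{\mathrm dt^l}(t\xi_i)\Big|_{t=0}.
\]
This coefficient is $0$ if $l\geq2$, and also if $l=1$ because $j_1\neq i$.
Thus \eqref{order} holds.

Let $\gamma$ satisfy \eqref{horizontal} with $\gamma(0)=x$ and $T$ small. For
smooth $f$,
\[
f(\gamma(t))=f(x)+\sum_j\int_0^th_j(\tau)\,(X_jf)(\gamma(\tau))\intd\tau.
\]
Apply this $u_i$ times, starting with $f=z_i^x$. By \eqref{order} all the
constant terms vanish, and so $|z_i^x(\gamma(T))|\lesssim T^{u_i}$. The
constant is uniform for $x\in K$ because $z^x(y)$ is smooth in $(x,y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{volumeprop}]
Let $N$ be a stratum of type $w$ and let $x_0\in N$. As all the ranks are
constant, the spaces $D^k\cap D'^{\,l}\cap TN$ form smooth subbundles of $TN$.
Choose a basis of $T_{x_0}N$ adapted to both flags, and extend it to a local
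frame $E_1,\dots,E_p$ of $TN$ such that $E_i$ is a section of
$D^{u_i}\cap D'^{\,v_i}\cap TN$. For $x,y\in N$ close to $x_0$ there is a
unique small $\xi\in\rea^p$ with $y=\exp(\sum_{i\leq p}\xi_iE_i)(x)$. We claim
that
\begin{equation}\label{box}
d(x,y)\approx\max_i|\xi_i|^{1/u_i},\qquad
d'(x,y)\approx\max_i|\xi_i|^{1/v_i}.
\end{equation}
By symmetry it suffices to prove the first estimate.

Since $D^{u_i}$ has constant rank along $N$, we can write
$E_i=\sum_{|I|\leq u_i}a_{i,I}X_I$ on $N$ near $x_0$, with smooth coefficients.
Hence the curve $t\mapsto\exp(t\sum_i\xi_iE_i)(x)$ satisfies \eqref{nsw} with
$\delta\approx\max_i|\xi_i|^{1/u_i}$. This gives the upper bound.

For the lower bound, extend the coefficients $a_{i,I}$ smoothly to $M$, so
that $E_i\in\cD^{u_i}$. The vectors $E_i(x_0)$ with $u_i=k$ are independent
modulo $D^{k-1}(x_0)\cap T_{x_0}N$, and hence modulo $D^{k-1}(x_0)$. We can
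therefore add brackets $E_{p+1},\dots,E_n$, of lengths $u_{p+1},\dots,u_n$, so
that the hypothesis of Lemma~\ref{privileged} holds at $x_0$. Since $\dim D^k$
is constant on $N$, it then holds on a compact neighbourhood of $x_0$ in $N$.
The fields $E_1,\dots,E_p$ are tangent to $N$, so $z^x(y)=(\xi,0)$, and the
lemma gives $|\xi_i|\lesssim d(x,y)^{u_i}$. This proves \eqref{box}.

Let $\lambda$ be the volume of a Riemannian metric on $N$. For $x\in N$ near
$x_0$ and small $r$ and $\rho$, the set $N\cap B(x,r)\cap B'(x,\rho)$ lies, in
the coordinates $\xi$, between two boxes with sides comparable to
$\min(r^{u_i},\rho^{v_i})$. The density of $\lambda$ in these coordinates is
bounded above and below uniformly in $x$. Thus \eqref{volume} holds near each
point of $N$, and hence on compact subsets.
\end{proof}

\subsection{Existence of strata}

The following lemma is a standard argument in analytic geometry.

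\begin{lemma}\label{ringlemma}
Let $\cR$ be a ring of real-analytic functions on an open subset of $\rea^q$
that is closed under partial differentiation. Fix a point $x$ and let
$\mathcal I=\{f\in\cR;\ f(x)=0\}$. Choose $f_1,\dots,f_c\in\mathcal I$ whose
differentials at $x$ form a basis of the span of
$\{\mathrm df(x);\ f\in\mathcal I\}$. Then every $f\in\mathcal I$ vanishes
near $x$ on $N=\{f_1=\dots=f_c=0\}$.
\end{lemma}

\begin{proof}
Order the coordinates so that $\det(\partial_jf_i(x))_{i,j\leq c}\neq0$. For
$j>c$ define a vector field $T_j$ by
\[
T_jg=\det\frac{\partial(f_1,\dots,f_c,g)}{\partial(x_1,\dots,x_c,x_j)}.
\]
These fields annihilate $f_1,\dots,f_c$ and form a frame of the analytic
manifold $N$ near $x$. They map $\cR$ into $\cR$, and by the choice of
$f_1,\dots,f_c$ they map $\mathcal I$ into $\mathcal I$. So if
$f\in\mathcal I$, then $f|_N$ and all its derivatives vanish at $x$, and the
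claim follows by analyticity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{strataprop}]
Strata depend only on the flags, and $M$ is covered by countably many charts.
So we work in a chart $\Omega\subset\rea^n$ and replace a Riemannian structure
by the coordinate fields. In case ii) we take the chart and the generating
fields to be analytic. Let $Z$ be the vector of all coefficients of the
remaining fields. Let $\cR$ be the countable ring of functions on $\Omega$
that are polynomials, with rational coefficients, in the coordinates and in
the derivatives of $Z$ of all orders. Given $x\in\Omega$, define $\mathcal I$,
$f_1,\dots,f_c$ and $N$ as in Lemma~\ref{ringlemma}. We claim that
\begin{equation}\label{vanish}
\text{every }f\in\mathcal I\text{ vanishes on a neighbourhood of $x$ in $N$.}
\end{equation}
In case ii) this is Lemma~\ref{ringlemma}.

In case iii), consider the submanifolds of the jet spaces over $\Omega$ of the
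form
\[
\Sigma=\{G_1=\dots=G_e=0,\ \mathrm dG_1\wedge\dots\wedge\mathrm dG_e\neq0\},
\]
where the $G_i$ are polynomials with rational coefficients. There are
countably many of them. By Thom's transversality theorem
\cite[Section 2.3]{EM02}, the families of vector fields whose jet extensions
are transverse to all these submanifolds, in all our charts, form a residual
set. Suppose that our family belongs to it, and let $f\in\mathcal I$. For some
$k$ the functions $f,f_1,\dots,f_c$ are compositions of $j^kZ$ with rational
polynomials that vanish at the point $j^kZ(x)$. Lemma~\ref{ringlemma}, applied
to the ring of rational polynomials at this point, gives a submanifold
$\Sigma$ through $j^kZ(x)$ on which all these polynomials vanish near
$j^kZ(x)$. By transversality the functions $G_i\circ j^kZ\in\mathcal I$ have
independent differentials at $x$. Hence $e\leq c$, and
$\widetilde N=(j^kZ)^{-1}(\Sigma)$ is a submanifold of codimension $e$. Near
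$x$ the functions $f,f_1,\dots,f_c$ vanish on $\widetilde N$. So
$\widetilde N\subset N$ near $x$, and since $\dim\widetilde N\geq\dim N$, the
two manifolds agree near $x$. This proves \eqref{vanish}.

It follows that any matrix with entries in $\cR$ has constant rank near $x$ in
$N$. Indeed, a minor that vanishes at $x$ vanishes nearby on $N$ by
\eqref{vanish}, and the other minors remain non-zero. Let $A_k$ and $A'_l$ be
the matrices with columns $X_I$, $|I|\leq k$, and $X'_I$, $|I|\leq l$, and let
$F$ be the Jacobian matrix of $(f_1,\dots,f_c)$. At $y\in N$ near $x$,
\[
\dim\ker\begin{pmatrix}A_k&-A'_l\\FA_k&0\end{pmatrix}
=\dim\big(D^k\cap D'^{\,l}\cap T_yN\big)+\dim\ker A_k+\dim\ker A'_l.
\]
These matrices have entries in $\cR$, and only finitely many $k$ and $l$ are
relevant. Thus $N\cap O$ is a stratum for some neighbourhood $O$ of $x$ taken
from a fixed countable base. There are only countably many choices of
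$f_1,\dots,f_c$ and $O$, so countably many strata cover $\Omega$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

In case i) the manifold $M$ is a stratum, and cases ii) and iii) are covered
by Proposition~\ref{strataprop}. So let $M$ be the union of strata $N_j$ with
types $w_j$. The weights are bounded, and hence $\cT$ is finite. Strata of
dimension $0$ are countable and may be disregarded. By
Proposition~\ref{volumeprop}, Theorem~\ref{auxthm} applies to the others.

Let $S\subset M$. Theorem~\ref{auxthm}~i), the continuity of $\varphi_{w_j}$
and \eqref{regular} give $\dim'(S\cap N_j)\leq\varphi_{w_j}(\dim S)$. By
countable stability, $\varphi\leq\max_{w\in\cT}\varphi_w$. The opposite
inequality follows from Theorem~\ref{auxthm}~ii), applied in each stratum with
$\min(\alpha,Q)$ in place of $\alpha$. Exchanging the two structures gives the
formula for $\varphi'$.

By definition, $\Delta$ is contained in the right-hand side of \eqref{region}.
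Conversely, suppose that $\beta\leq\varphi(\alpha)$ and
$\alpha\leq\varphi'(\beta)$. Choose $w\in\cT$ with
$\varphi_w(\alpha)\geq\beta$, and then $a\leq\min(\alpha,Q)$ with
$\varphi_w(a)=\beta$. Theorem~\ref{auxthm}~ii), applied with $a$ in place of
$\alpha$, gives a compact set $S_1$ such that
\[
\hmeas_d^\alpha(S_1)<\infty,\qquad0<\hmeas_{d'}^\beta(S_1)<\infty.
\]
In the same way there is a compact set $S_2$ such that
\[
0<\hmeas_d^\alpha(S_2)<\infty,\qquad\hmeas_{d'}^\beta(S_2)<\infty.
\]
Both measures of $S_1\cup S_2$ are positive and finite. In particular
$(\alpha,\beta)\in\Delta$. \qed

\section{Proof of Theorem~\ref{smooththm}}

\begin{proof}[Proof of i)]
The functions $\varphi$ and $\varphi'$ are clearly non-decreasing. The
supremum defining $\varphi(\alpha)$ is attained by a countable union of sets,
and this union is contained in a Borel set of the same $d$-dimension. So there
is a Borel set $S$ with $\dim S\leq\alpha$ and $\dim' S=\varphi(\alpha)$. By
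Howroyd's theorem, $S$ contains a compact set of any $d'$-dimension less than
$\varphi(\alpha)$.

If $\beta\leq\varphi(\alpha)$ and $\alpha\leq\varphi'(\beta)$, there is
therefore a set $S_1$ with $\dim S_1\leq\alpha$ and $\dim' S_1=\beta$, and
likewise a set $S_2$ with $\dim S_2=\alpha$ and $\dim' S_2\leq\beta$. Their
union shows that $(\alpha,\beta)\in\Delta$. This proves \eqref{region}.

Next let $0<\alpha_1<\alpha<a$ and $0<b<\varphi(\alpha)$. Choose a compact
$Y\subset S$ with $\dim' Y>b$. Lemma~\ref{mainlemma} with $t=\alpha_1/a$ gives
$\varphi(\alpha_1)\geq\alpha_1b/a$. Letting $a\to\alpha$ and
$b\to\varphi(\alpha)$ shows that
$\varphi(\alpha_1)/\alpha_1\geq\varphi(\alpha)/\alpha$. The same argument
applies to $\varphi'$.
\end{proof}

\begin{proof}[Proof of ii)]
A small open neighbourhood of a regular point $x$ is a stratum of type $w(x)$.
So $\varphi'\geq\varphi'_{w(x)}$ by Proposition~\ref{volumeprop} and
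Theorem~\ref{auxthm}~ii), with the metrics exchanged.

Now let $x\in M$ be arbitrary. Lemma~\ref{privileged}, applied to $X'$ with
$K=\{x\}$, gives a smooth chart in which $B'(x,\rho)$ is contained in a box
with sides comparable to $\rho^{v_i(x)}$. Hence there is an integer $C(x)$
such that for $r,\rho\leq1/C(x)$ the ball $B'(x,\rho)$ can be covered by
\[
C(x)\prod_i\max\big(1,\rho^{v_i(x)}r^{-1}\big)
\]
sets of $d$-diameter at most $r$. Split $M$ into countably many sets on each
of which $w(x)$ and $C(x)$ are constant. On such a set the bound above is
\eqref{count} with the metrics exchanged. As in the proof of
Theorem~\ref{auxthm}~i), its subsets $S$ therefore satisfy
$\dim S\leq\varphi'_{w(x)}(\dim' S)$. Thus $\varphi'$ is at most the maximum of
$\varphi'_{w(x)}$ over all $x\in M$.

The functions $\dim D'^{\,k}$ are lower semicontinuous and integer valued, so
the regular points are dense. A regular point $y$ close to $x$ has
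$v_i(y)\leq v_i(x)$ for every $i$, and then
$\varphi'_{w(x)}\leq\varphi'_{w(y)}$. So the maximum may be restricted to
regular points.
\end{proof}

\begin{proof}[Proof of iii)]
Choose an odd integer $s\geq3$ such that $\psi(\alpha)\leq s\alpha$ on
$[0,k]$, and define a metric on $\rea^k\times\rea^k$ by
\[
\varrho((y,z),(\tilde y,\tilde z))=|y-\tilde y|+|z-\tilde z|^{1/s}.
\]
For rational $a\in(0,k)$ let $\tau=2^{-k/a}<1/2$ and
$\kappa=sa/\psi(a)\in[1,s]$, and let
\[
F_a=\Big\{\Big(\sum_{j\geq1}\tau^j\omega_j,\
\sum_{j\geq1}\tau^{\kappa j}\omega_j\Big);\ \omega_j\in\{0,1\}^k\Big\}.
\]
If the sequences of two points first differ at the index $j$, then their
Euclidean distance is comparable to $\tau^j$ and their $\varrho$-distance to
$\tau^{\kappa j/s}$. Hence $\dim F_a=a$, and every $S\subset F_a$ has
$\varrho$-dimension $(\psi(a)/a)\dim S$. Euclidean translations and
homotheties are bi-Lipschitz for both metrics. Let $F$ be a compact set
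consisting of the origin and of one translated and scaled copy of each $F_a$,
with the copies converging to the origin.

Let $h\geq0$ be a smooth function on $\rea^{2k}$ whose zero set is $F$ and all
of whose derivatives vanish on $F$. In coordinates
$(x,y,z)\in\rea\times\rea^k\times\rea^k$, let $X'$ consist of the fields
\[
\partial_x,\qquad\partial_{y_i},\qquad
\big(x^{s-1}+h(y,z)\big)\partial_{z_i},\qquad i=1,\dots,k.
\]
Their brackets of length at most $s$ span everywhere. Outside $\{0\}\times F$
the fields themselves span, so there $d'$ is locally bi-Lipschitz equivalent
to $d$.

On $\{0\}\times F$ we have $d'\approx\varrho$ at small distances. To see this,
take two points with $\varrho$-distance $\delta$. Move to $x=\delta$, change
$y$ and $z$ along straight lines, and return to $x=0$. This takes time
$\lesssim\delta$. Conversely, a curve of the form \eqref{horizontal} that
starts in $\{0\}\times F$ and runs for a short time $T$ stays within Euclidean
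distance $\lesssim T$ of its starting point. Along it
$x^{s-1}+h\lesssim T^{s-1}$, so $y$ changes by $\lesssim T$ and $z$ by
$\lesssim T^s$.

Let $\alpha\in(0,k]$. By countable stability, a set with $\dim S\leq\alpha$
satisfies
\[
\dim' S\leq\max\Big(\alpha,\ \sup_a\frac{\psi(a)}a\min(\alpha,a)\Big)
\leq\psi(\alpha).
\]
The last step uses the monotonicity of $\psi$ when $a\leq\alpha$ and that of
$\psi(a)/a$ when $a>\alpha$. On the other hand, for rational $a<\alpha$ the
copy of $F_a$ shows that
$\varphi(\alpha)\geq\psi(a)\geq(a/\alpha)\psi(\alpha)$. Letting $a\to\alpha$
gives $\varphi(\alpha)=\psi(\alpha)$. Finally $\varphi(0)=0$, since
$\varphi(0)\leq\varphi(\alpha)\leq s\alpha$ for every $\alpha\in(0,k]$.
\end{proof}

\end{document}
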